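\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheoremstyle{main}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{main}
\newtheorem*{mainthm}{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SOut}{SOut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\Lam}{\mathcal L}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
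\def\Z{\mathbb Z}
\def\F{\mathbb F}

\title[The sharp bound for outer actions on RAAGs]{The sharp bound for outer
actions of $\Out(F_n)$ on small right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geqslant 3$, and put $b(n)=2^n-2$, except that $b(4)=7$. We determine
the graphs with fewer than $b(n)$ vertices whose RAAG admits a non-trivial
outer action of $\SOut(F_n)$. The bound is optimal for every $n$; the previous
one was quadratic in $n$. In particular, $b(n)$ is the least $m\neq n$ for which
there is a non-trivial homomorphism $\SOut(F_n)\to\Out(F_m)$.

We also prove that the smallest set on which $\SAut(F_n)$ acts non-trivially
has exactly $b(n)+1$ elements.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with homomorphisms $\SOut(F_n)\to\Out(A_\Gamma)$,
where $\SOut(F_n)$ is the subgroup of $\Out(F_n)$ acting on $H_1(F_n)$ with
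determinant one, and $A_\Gamma$ is the right-angled Artin group (RAAG) defined
by a finite simplicial graph $\Gamma$.

The case which has received most attention is that of a discrete graph, where
the target is $\Out(F_m)$. Bogopolski--Puga~\cite{BP} and
Bridson--Vogtmann~\cite{BV12} constructed embeddings $\Out(F_n)\to\Out(F_m)$
for $m=r^n(n-1)+1$, with $r>1$ coprime to $n-1$. The known obstructions cover a
much smaller range. For $m\neq n$, every homomorphism $\Out(F_n)\to\Out(F_m)$
kills $\SOut(F_n)$ when $n>8$ and $m\leqslant 2n-2$, by
Bridson--Vogtmann~\cite{BV03,BV12}, and when $n\geqslant 6$ and
$m<\binom n2$, by Kielak~\cite{K13}. For large even $n$, the results of
\cite{K13} and of Baumeister--Kielak--Pierro~\cite{BKP} extend this to
$m<\binom{n+1}2$.

\smallskip
For general graphs, each of the following conditions yields a non-trivial
homomorphism.
\begin{itemize}
\item[(S)] $\Gamma$ has $n$ distinct vertices with equal stars.
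\item[(J)] $\Gamma$ is the join of the discrete graph on $n$ vertices with
another, possibly empty, graph.
\end{itemize}
Under (S) we act through $\SL_n(\Z)$ on the free abelian group spanned by the
$n$ vertices, and under (J) we act on the direct factor $F_n$.
Wade~\cite{Wade} showed that (S) is necessary for $\SL_n(\Z)$, $n\geqslant 3$,
to map to $\Out(A_\Gamma)$ with infinite image. For $\SOut(F_n)$, Kielak proved
the following.

\begin{thm}[\cite{K16}]\label{old}
If $n\geqslant 6$ and $\Gamma$ has fewer than $\frac12\binom n2$ vertices, then
a non-trivial homomorphism $\SOut(F_n)\to\Out(A_\Gamma)$ exists only when
\textup{(S)} or \textup{(J)} holds.
\end{thm}

We find the exact range in which this statement is true. Set
\[
b(n)=\begin{cases}7&\text{if } n=4,\\ 2^n-2&\text{otherwise.}\end{cases}
\]

\begin{mainthm}[\ref{main}]
Let $n\geqslant 3$, and let $\Gamma$ have fewer than $b(n)$ vertices. There is a
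non-trivial homomorphism $\SOut(F_n)\to\Out(A_\Gamma)$ if and only if $\Gamma$
satisfies \textup{(S)} or \textup{(J)}. This equivalence fails for the discrete
graph with $b(n)$ vertices.
\end{mainthm}

As in~\cite{K16}, the problem reduces to understanding actions on free groups
and on finite sets. For free groups we prove

\begin{mainthm}[\ref{free}]
Let $n\geqslant 3$, $m<b(n)$ and $m\neq n$. Then every homomorphism
$\SOut(F_n)\to\Out(F_m)$ is trivial.
\end{mainthm}

Hence, for even $n\geqslant 4$, the least $m>n$ such that $\Out(F_n)$ embeds in
$\Out(F_m)$ lies between $b(n)$ and $2^n(n-1)+1$. We do not determine this
number; our examples of rank $b(n)$ have finite image.

The bound $b(n)$ comes from a result on linear representations.

\begin{mainthm}[\ref{unipotent}]
Let $n\geqslant 3$, and let $V$ be a complex representation of $\SAut(F_n)$ with
$\dim V<b(n)$. If $n=3$, assume that $V$ is defined over $\Q$. Then every
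Nielsen transvection acts unipotently on $V$.
\end{mainthm}

It follows that the smallest set on which $\SAut(F_n)$ acts non-trivially has
$b(n)+1$ elements (Corollary~\ref{sets}). This answers a question left open
in~\cite{BKP}, where a weaker exponential bound was obtained. The use of
subgroups $F_2\times F_2$ to constrain representations of $\Aut(F_n)$ goes back
to Formanek--Procesi~\cite{FP}; see also Avni--Gelander~\cite{AG} for
quasi-unipotence results which hold in all dimensions.

To deduce Theorem~\ref{free} we follow the plan of~\cite{BV12,K13,K15}: we
determine how the symmetry groups of the rose and of the cage act on
$H^1(F_m)$, and then realise the latter group on a graph. In those papers,
representations such as $\bigwedge^2H^1(F_n)$ are controlled by their dimension,
which is impossible in our range. We exclude them with the attracting
laminations of Bestvina--Feighn--Handel~\cite{BFH}
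(Proposition~\ref{disjoint}). The graphs are then handled by counting the
cohomology classes of their edges (Proposition~\ref{cage}). For $n\geqslant 5$
neither of these two steps needs any bound on $m$.

\section{The tools}

\subsection{Automorphisms of free groups}

Throughout, $n\geqslant 3$, and $a_1,\dots,a_n$ is a basis of $F_n$.
Automorphisms act on the left, and fix the generators which are not mentioned.
For a word $u$ not involving $a_i$ we put
\[
\rho_{i,u}\colon a_i\mapsto a_iu,\qquad
\lambda_{i,u}\colon a_i\mapsto u^{-1}a_i .
\]
Both depend homomorphically on $u$. The \emph{transvections}
$\rho_{ij}=\rho_{i,a_j}$ and $\lambda_{ij}=\lambda_{i,a_j}$ generate
$\SAut(F_n)$, the preimage of $\SOut(F_n)$ in $\Aut(F_n)$; see~\cite{Gersten}.
We also use
\[
\gamma_{ij}=\rho_{ij}\lambda_{ij},\qquad
\epsilon_i\colon a_i\mapsto a_i^{-1},\qquad
\omega_{ij}\colon a_i\mapsto a_j,\ a_j\mapsto a_i^{-1}.
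\]
The following relations are immediate.
\begin{itemize}
\item[(R1)] If $k\neq j$ and $l\neq i$ then $[\lambda_{ij},\rho_{kl}]=1$. If also
$k\neq i$, then $[\rho_{ij},\rho_{kl}]=[\lambda_{ij},\lambda_{kl}]=1$.
\item[(R2)] For distinct $i,j,l$ we have
$\rho_{jl}\rho_{ij}\rho_{jl}^{-1}=\rho_{ij}\rho_{il}$ and
$\rho_{jl}\gamma_{ij}\rho_{jl}^{-1}=\gamma_{ij}\gamma_{il}$.
\item[(R3)] Conjugation by $\epsilon_k$ inverts $\rho_{ij}$ and $\lambda_{ij}$ if
$k=j$, swaps them if $k=i$, and fixes them otherwise.
\end{itemize}

\begin{dfn}[Subgroups]
Let $W$ be the group of signed permutations of the basis with determinant one.
It is generated by the $\omega_{ij}$. Its diagonal subgroup $E$ is generated by
the elements $\omega_{ij}^2=\epsilon_i\epsilon_j$.

Let $F=\langle a_1,a_2\rangle$. For $i\geqslant 3$ let
$R_i=\{\rho_{i,u}\mid u\in F\}$ and $L_i=\{\lambda_{i,u}\mid u\in F\}$. These
groups commute with each other, and we put
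\[
P=\prod_{i\geqslant 3}R_i\times L_i .
\]
Let $B_{ij}=\langle\rho_{ij},\lambda_{ij},\rho_{ji},\lambda_{ji}\rangle$, so that
$B_{12}=\SAut(F)$, and let $I\leqslant B_{12}$ be the group of inner
automorphisms of $F$.
\end{dfn}

The group $B_{12}$ normalises $P$, and $B_{12}/I=\SL_2(\Z)$ by Nielsen's theorem.
In $\Out(F_n)$, the image of $I$ is contained in the image of $P$.

We will use three known results.

\begin{thm}[Bridson--Vogtmann \cite{BV11}]\label{small}
Every real representation of $\SAut(F_n)$ of dimension less than $n$ is trivial.
\end{thm}

\begin{thm}[Culler \cite{Culler}; Khramtsov \cite{Kh}; Zimmermann \cite{Zi}]
\label{realise}
Every homomorphism from a finite group to $\Out(F_m)$ is induced by an action on
a finite connected graph of rank $m$.
\end{thm}

The separating edges of such a graph form an invariant forest. We collapse it,
and so assume that there are no separating edges.

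\begin{thm}[Toinet \cite{Toinet}; Wade \cite{Wade}]\label{torelli}
The kernel of the action of $\Out(A_\Gamma)$ on $H_1(A_\Gamma)$ is torsion free.
\end{thm}

\begin{cor}\label{homology}
If $\phi\colon\SOut(F_n)\to\Out(A_\Gamma)$ induces the trivial action on
$H_1(A_\Gamma)$, then $\phi$ is trivial.
\end{cor}
\begin{proof}
By Theorem~\ref{torelli}, $\phi$ kills $W$. All transvections are conjugate under
$W$, so they have the same image, and (R2) shows that this image is trivial.
\end{proof}

\subsection{Linear representations of \texorpdfstring{$\SAut(F_n)$}{SAut(Fn)}}

Representations are finite dimensional, and complex unless stated otherwise. By
Kolchin's theorem, a normal subgroup which acts by unipotent matrices acts
trivially on every composition factor. We will use this fact repeatedly.

\begin{lem}\label{triangular}
Let $n\geqslant 4$, and let $V$ be a representation of $\SAut(F_n)$ of dimension
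$d<4^{n-2}$. Then the action of $P$ on $V$ is triangularisable.
\end{lem}
\begin{proof}
It suffices to show that $[P,P]$ acts by unipotent matrices. For $u\in F$, the
elements $\rho_{i,u}$ and $\lambda_{i,u}$ with $i\geqslant 3$ are conjugate under
$W$. So we need only show that $\rho_{3,u}$ is unipotent for $u\in[F,F]$. Suppose
that it is not. Replacing $u$ by a power, we may assume that
$t=\tr\rho_{3,u}\neq d$.

Let $j\in S\subseteq\{3,\dots,n\}$. In the basis obtained by replacing $a_i$ with
$a_ia_j^{-1}$ for all $i\in S\smallsetminus\{j\}$, the product
$\prod_{i\in S}\rho_{i,u}$ becomes $\rho_{j,u}$. It therefore has trace $t$, and
\[
\tr\prod_{i=3}^n(1-\rho_{i,u})=d+t\sum_{S\neq\emptyset}(-1)^{|S|}=d-t\neq0 .
\]
Thus this operator is non-zero on some composition factor
$U=\bigotimes_{i}\alpha_i\otimes\beta_i$ of the $P$-module $V$, where $\alpha_i$
and $\beta_i$ are irreducible representations of $R_i$ and $L_i$. In particular
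$\alpha_i(\rho_{i,u})\neq1$. As $u\in[F,F]$, we get $\dim\alpha_i\geqslant 2$ for
every $i$.

Let $J=\{i\mid\dim\beta_i=1\}$. Then $\dim U\geqslant 4^{n-2}2^{-|J|}$.
Conjugation by $\epsilon_1\epsilon_i$ swaps $R_i$ with $L_i$ and preserves the
other factors of $P$. Twisting $U$ by products of these elements with $i\in J$
gives $2^{|J|}$ composition factors of $V$, which are distinguished by the
dimensions of their tensor factors. Hence $d\geqslant 4^{n-2}$, a contradiction.
\end{proof}

\begin{lem}\label{jordan}
Let $x,y\in\GL(V)$ be simultaneously triangularisable, and suppose that their
semisimple parts $s,t$ commute with both $x$ and $y$. Then $st$ is the
semisimple part of $xy$.
\end{lem}
\begin{proof}
The Jordan components of a matrix are polynomials in it. Hence $s$ and $t$
commute, so $st$ is semisimple. Also $(s^{-1}x)(t^{-1}y)$ is unitriangular, and it
commutes with $st$.
\end{proof}

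\begin{lem}\label{steinberg}
Let $V$ be a representation of $\SAut(F_n)$ on which $P$ is triangularisable.
Suppose that $\rho_{31}$ and $\lambda_{31}$ have the same semisimple part, and
that it has order two. Then the semisimple parts $s_{ij}$ of the $\rho_{ij}$
generate a copy of $\SL_n(\F_2)$ in $\GL(V)$.
\end{lem}
\begin{proof}
Conjugating by $W$, we see that $s_{ij}$ is an involution, and is also the
semisimple part of $\lambda_{ij}$. By (R1) it commutes with $\rho_{kl}$, and hence
with $s_{kl}$, whenever $k\neq j$ and $l\neq i$.

Let $i,j,l$ be distinct. The group $\langle\rho_{ij},\rho_{il}\rangle$ is conjugate
into $P$, so (R2) and Lemma~\ref{jordan} give
\[
\rho_{jl}s_{ij}\rho_{jl}^{-1}=s_{ij}s_{il}.
\]
Since $\rho_{jl}$ commutes with $s_{il}$, its square commutes with $s_{ij}$. The
unipotent part of $\rho_{jl}$ is the unipotent square root of $\rho_{jl}^2$, so it
commutes with $s_{ij}$ as well. Therefore $s_{jl}s_{ij}s_{jl}=s_{ij}s_{il}$, that
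is, $[s_{ij},s_{jl}]=s_{il}$.

We have verified Steinberg's relations, which present the simple group
$\SL_n(\F_2)$; see~\cite[Theorem 9]{Steinberg}.
\end{proof}

\begin{lem}\label{orbits}
Let $r\geqslant 2$, and let $x\colon\Z^r\to\C^*$ be a non-trivial homomorphism. If
$x$ has order two, then its $\SL_r(\Z)$-orbit consists of all $2^r-1$
homomorphisms of order two. Otherwise the orbit has at least
$3^r-1>2(2^r-1)$ elements.
\end{lem}
\begin{proof}
If $x$ has infinite image then the orbit is infinite. If the image has order $q$,
then the orbit consists of all epimorphisms onto this cyclic group. There are
$q^r\prod_{p\mid q}(1-p^{-r})$ of these, with $p$ running over primes.
\end{proof}

\begin{thm}\label{unipotent}
Let $n\geqslant 3$, and let $V$ be a complex representation of $\SAut(F_n)$ with
$\dim V<b(n)$. If $n=3$, assume that $V$ is defined over $\Q$. Then every
transvection, and every element of $P$, acts unipotently on $V$.
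\end{thm}
\begin{proof}
It suffices to show that $P$ is triangularisable and that transvections are
unipotent, since $P$ is generated by transvections.

\medskip\noindent\textbf{Case 1:} $n\geqslant 4$.

Lemma~\ref{triangular} applies. Suppose that transvections are not unipotent. The
elements $\rho_{i1},\lambda_{i1}$ with $2\leqslant i\leqslant n$ commute. We call
their joint eigenvalues, counted with algebraic multiplicity, the
\emph{weights}. We write a weight as $(x,y)$, where $x_i$ is the eigenvalue of
$\rho_{i1}$ and $y_i$ that of $\lambda_{i1}$, and we put $z_i=x_iy_i$.

The group $[P,P]$ acts trivially on the composition factors of $V$ as a module
over $\langle P,\rho_{21},\lambda_{21}\rangle$. Modulo $[P,P]$, the element
$\rho_{32}$ commutes with $\rho_{i1}$ and $\lambda_{i1}$ for $i\geqslant 3$, and
\[
\rho_{32}^{-1}\rho_{21}\rho_{32}=\rho_{31}\rho_{21},\qquad
\rho_{32}^{-1}\lambda_{21}\rho_{32}=\rho_{31}^{-1}\lambda_{21}.
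\]
The indices $2,3$ may be replaced by any distinct $i,j\geqslant 2$. So the
multiset of weights is invariant under each of the moves
\begin{equation}\label{move}
(x_i,y_i)\mapsto(x_ix_j,\;y_ix_j^{-1})
\end{equation}
which leave the other coordinates alone. These moves preserve $z$, and generate
the usual action of $\SL_{n-1}(\Z)$ on $x$.

There is a weight with $x\neq1$. When $n=4$, Lemma~\ref{orbits} already gives the
contradiction $\dim V\geqslant 7$. Let $n\geqslant 5$. As
$\dim V<2(2^{n-1}-1)$, the same lemma shows that there are exactly $2^{n-1}-1$
weights with $x\neq1$, one for each non-trivial $x\in\{\pm1\}^{n-1}$. In
particular, all eigenvalues of transvections are $\pm1$.

The moves~\eqref{move} permute these weights transitively, so they share the same
$z$. Even permutations of $a_2,\dots,a_n$ permute them too, and hence
$z=(\zeta,\dots,\zeta)$ for some $\zeta=\pm1$. The same is true of a weight with
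$y_i\neq1$ for some $i$, since conjugation by $\epsilon_1\epsilon_i$ swaps $x_i$
with $y_i$ and preserves $z$. Thus the semisimple part $c_1$ of $\gamma_{i1}$ does
not depend on $i$: it is $1$ on the generalised eigenspace of the trivial weight,
and $\zeta$ on all the others.

If $\zeta=1$, then Lemma~\ref{steinberg} embeds $\SL_n(\F_2)$ in $\GL(V)$. This is
impossible, since for $n\geqslant 5$ the smallest non-trivial complex
representation of this group has dimension $2^n-2$, by
Tiep--Zalesskii~\cite{TZ}.

Let $\zeta=-1$. Conjugating by $W$, we see that for each $j$ the semisimple part
of $\gamma_{ij}$ is an involution $c_j$ independent of $i$. If $k\neq j$, then
$c_j$ commutes with $\rho_{kl}$ and $\lambda_{kl}$, as we see from (R1) by choosing
$i\notin\{j,k,l\}$. In particular, for distinct $i,j,l$, both $c_j$ and $c_l$
commute with $\gamma_{ij}$ and $\gamma_{il}$, and so with each other. The group
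$\langle\gamma_{ij},\gamma_{il}\rangle$ is conjugate into $P$, and therefore (R2)
and Lemma~\ref{jordan} give
\[
\rho_{jl}c_j\rho_{jl}^{-1}=c_jc_l .
\]
The other $c_k$ commute with $\rho_{jl}$. So the set of joint eigenvalues of
$c_1,\dots,c_n$ is an $\SL_n(\F_2)$-invariant subset of $\{\pm1\}^n$. It contains
a non-trivial element, and hence $\dim V\geqslant 2^n-1$, a contradiction.

\medskip\noindent\textbf{Case 2:} $n=3$.

Now $\dim V\leqslant 5$ and $P=R_3\times L_3$. Suppose that some composition
factor $\alpha\otimes\beta$ of the $P$-module $V$ is not one-dimensional. Since
$\epsilon_1\epsilon_3$ swaps $R_3$ with $L_3$, either there is a single such
factor, with $(\dim\alpha,\dim\beta)=(2,2)$, or there are two, with dimensions
$(2,1)$ and $(1,2)$. In both cases $R_3\cong F$ has, up to isomorphism, exactly
one composition factor $\alpha$ of dimension two.

This $\alpha$ is invariant under $\SAut(F)$, so the images of $a_1$, $a_2$,
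$a_1a_2$ and $a_1a_2^{-1}$ are conjugate. Hence they have determinant one, and the
identity $\tr(gh)+\tr(gh^{-1})=\tr g\tr h$ shows that their common trace is $0$ or
$2$. Trace $2$ would give $\tr\alpha([a_1,a_2])=2$, making $\alpha$ reducible. So
the trace is $0$, and $\alpha$ is the two-dimensional representation of the
quaternion group. As $V$ is defined over $\Q$, the multiplicity of $\alpha$ is
even. Thus $\rho_{31}^2$ has the eigenvalue $-1$ with multiplicity at least four.
So do its conjugates $\rho_{21}^2$ and $(\rho_{31}\rho_{21})^2$. This is impossible
in dimension at most five, because $\rho_{21}$ and $\rho_{31}$ commute.

Hence $P$ is triangularisable, and its composition factors are pairs
$(\alpha,\beta)$ of characters of $F$. They are permuted by $\SL_2(\Z)$, and take
values in $\{\pm1\}$ by Lemma~\ref{orbits}. A pair with $\alpha\neq\beta$ would
have six images under $\SL_2(\Z)$ and the swap, so $\alpha=\beta$ for every pair.
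The commuting elements $\rho_{31}$ and $\lambda_{31}$ therefore have the same
semisimple part, of order at most two. If the order were two, then
Lemma~\ref{steinberg} would embed $\SL_3(\F_2)$ in $\GL_5(\Q)$, since the
semisimple part of a rational matrix is rational. But $\GL_5(\Q)$ has no element
of order seven.
\end{proof}

\subsection{Actions on finite sets}

\begin{cor}\label{sets}
Let $n\geqslant 3$. The smallest set on which $\SAut(F_n)$ acts non-trivially has
$b(n)+1$ elements, and the same holds for $\SOut(F_n)$.
\end{cor}
\begin{proof}
Given an action on at most $b(n)$ points, apply Theorem~\ref{unipotent} to the
space of functions with sum zero. Transvections act on it unipotently and with
finite order, and so trivially. Hence the action is trivial.

Conversely, both groups map onto $\SL_n(\F_2)$. This group acts faithfully on the
$2^n-1$ non-zero vectors of $\F_2^n$, and $\SL_4(\F_2)\cong\Alt_8$.
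\end{proof}

\subsection{Commuting subgroups of \texorpdfstring{$\Out(F_m)$}{Out(Fm)}}

Let $m\geqslant 2$. We recall some material from \cite[Sections 2 and 3]{BFH}. A
\emph{line} in a marked graph $X$ of rank $m$ is an unoriented bi-infinite
reduced edge path. The sets of lines containing a given finite path form a basis
of a topology. The resulting space does not depend on $X$, and $\Out(F_m)$ acts
on it. Given a set of lines $\Omega$, an \emph{$\Omega$-segment} is a finite edge
path contained in a line of $\Omega$. For a homotopy equivalence $f$ of graphs
taking vertices to vertices, $f_\#(\sigma)$ denotes the tightened image of a path
$\sigma$.

\begin{itemize}
\item[(L1)] There is a constant $C=C(f)$ such that, if $\sigma$ is a finite subpath
of a path or line $\tau$, then removing $C$ edges from each end of $f_\#(\sigma)$
leaves a (possibly trivial) subpath of $f_\#(\tau)$ \cite[Lemma 2.3.1]{BFH}.

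\item[(L2)] Each $\theta\in\Out(F_m)$ has a finite set $\Lam(\theta)$ of
\emph{attracting laminations}, which are closed sets of lines. It is unchanged on
passing to a positive power of $\theta$, and is permuted by the centraliser of
$\theta$ \cite[Definition 3.1.5, Lemma 3.1.13]{BFH}.

\item[(L3)] A positive power of $\theta$ is represented by a relative train track
map $f\colon X\to X$ whose exponentially growing strata are aperiodic. We write
$\emptyset=X_0\subset X_1\subset\cdots$ for the invariant filtration and $S_r$ for
the $r$th stratum. If $S_r$ is not exponentially growing and $e$ is an edge of
$S_r$, then $f^k_\#(e)$ crosses $S_r$ at most once. If $S_r$ is exponentially
growing, then these paths are called \emph{$k$-tiles}. For $j\leqslant k$, a
$k$-tile is a concatenation of $j$-tiles and paths in $X_{r-1}$. A given tile
occurs in every $j$-tile once $j$ is large. There is $\Lambda_r\in\Lam(\theta)$
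whose segments are exactly the subpaths of tiles \cite[3.1.7--3.1.14]{BFH}.

\item[(L4)] For an attracting lamination $\Lambda$, there is a homomorphism from
its stabiliser to $\Z$ whose kernel consists of those $\psi$ with
$\Lambda\notin\Lam(\psi)\cup\Lam(\psi^{-1})$ \cite[Corollary 3.3.1]{BFH}.
\end{itemize}

\begin{dfn}
Let $u\in H^1(F_m;\C)$ be represented by a cellular cochain $\kappa$ on a marked
graph. We say that $u$ is \emph{unbounded on} a set of lines $\Omega$ if $\kappa$
is unbounded on the set of $\Omega$-segments.
\end{dfn}

This does not depend on $\kappa$, since coboundaries are bounded on paths. By (L1)
it does not depend on the marked graph either.

\begin{lem}\label{lamination}
Suppose that $\theta^*u=\mu u$ with $|\mu|>1$. Let $\Omega$ be a closed set of
lines, invariant under a positive power of $\theta$, on which $u$ is unbounded.
Then $\Omega$ contains some $\Lambda\in\Lam(\theta)$ on which $u$ is unbounded.
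\end{lem}
\begin{proof}
Passing to a power, we assume that $\theta$ preserves $\Omega$ and is represented
by $f\colon X\to X$ as in (L3). Let $\kappa$ represent $u$ on $X$. Let $r$ be
minimal such that $\kappa$ is unbounded on the $\Omega$-segments lying in $X_r$.
Write $\ell(\sigma)$ for the number of times a path $\sigma$ crosses edges of
$S_r$. By minimality there is a constant $D$ with
\begin{equation}\label{length}
|\kappa(\sigma)|\leqslant D\,(1+\ell(\sigma))
\end{equation}
for all $\Omega$-segments $\sigma$ in $X_r$.

For such a $\sigma$, let $\sigma'$ be $f_\#(\sigma)$ with $C(f)$ edges removed from
each end. This is again an $\Omega$-segment in $X_r$. As $f^*\kappa-\mu\kappa$ is a
coboundary, there is a constant $D'$ with
$|\kappa(\sigma')|\geqslant|\mu||\kappa(\sigma)|-D'$. Choose $\sigma_0$ with
$|\kappa(\sigma_0)|>D'/(|\mu|-1)$, and set $\sigma_{k+1}=\sigma_k'$. Then
$|\kappa(\sigma_k)|\to\infty$, and $\sigma_k$ is a subpath of $f^k_\#(\sigma_0)$ by
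(L1).

Let $\sigma_0$ have $p$ edges. Then $f^k_\#(\sigma_0)$, and hence $\sigma_k$, is a
concatenation of at most $p$ pieces, each a subpath of $f^k_\#(e)$ for an edge $e$
of $\sigma_0$. We can thus pick a piece $\tau_k$ of each $\sigma_k$ so that
$|\kappa(\tau_k)|\to\infty$. By~\eqref{length}, $\ell(\tau_k)\to\infty$. Therefore
$S_r$ is exponentially growing, and for large $k$ the path $\tau_k$ lies in a
$k$-tile. So $u$ is unbounded on $\Lambda_r$.

Fix $j$. Since $\ell(\tau_k)\to\infty$, for large $k$ the $\Omega$-segment $\tau_k$
contains a whole $j$-tile. It follows that every tile is an $\Omega$-segment. As
$\Omega$ is closed, $\Lambda_r\subseteq\Omega$.
\end{proof}

\begin{lem}\label{shared}
Let $\theta,\psi\in\Out(F_m)$ commute. Suppose that $\theta^*u=\mu u$ and
$\psi^*u=\nu u$, where $u\neq0$ and $|\mu|,|\nu|>1$. Then
$\Lam(\theta)\cap\Lam(\psi)\neq\emptyset$.
\end{lem}
\begin{proof}
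The class $u$ is unbounded on the set of all lines. By Lemma~\ref{lamination} it
is unbounded on some member of the finite set $\Lam(\theta)\cup\Lam(\psi)$. Choose
such a member $\Lambda$ minimal under inclusion; by symmetry we may assume that
$\Lambda\in\Lam(\theta)$. A positive power of $\psi$ preserves $\Lambda$, by (L2).
So $\Lambda$ contains some $\Lambda'\in\Lam(\psi)$ on which $u$ is unbounded, and
$\Lambda'=\Lambda$ by minimality.
\end{proof}

\begin{lem}\label{eigenvalue}
Let $B\leqslant\GL(U)$ be a non-trivial irreducible group generated by unipotent
elements, and let $B_0$ be a subgroup of finite index. Then some element of
$[B_0,B_0]$ has an eigenvalue of modulus greater than one.
\end{lem}
\begin{proof}
We may assume that $B_0$ is normal. The Zariski closure of $B$ is connected and
reductive, and has no non-trivial characters. It is thus semisimple, and so
perfect. Hence $B_1=[B_0,B_0]$ is Zariski dense in it, and $B_1$ spans
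$\operatorname{End}(U)$ by Burnside's theorem.

If the conclusion fails, then the trace is bounded on $B_1$. The trace form is
non-degenerate, so $B_1$ is bounded, and preserves a positive definite Hermitian
form. By irreducibility this form is unique up to scaling, so $B$ acts by
similarities. A unipotent similarity is trivial, and hence so is $B$, a
contradiction.
\end{proof}

\begin{prop}\label{disjoint}
Let $B$ and $B'$ be commuting subgroups of $\Out(F_m)$, each generated by elements
which act unipotently on $V=H^1(F_m;\C)$. Then on each composition factor of the
$B\times B'$-module $V$, one of $B$ and $B'$ acts trivially. Consequently, if
$g\in B$ and $g'\in B'$ have finite order, then
\[
(1-g)(1-g')=0\quad\text{on } V.
\]
\end{prop}
\begin{proof}
Suppose that $U\otimes U'$ is a composition factor, where $U$ and $U'$ are
non-trivial irreducible modules over $B$ and $B'$. By Lemma~\ref{eigenvalue} there
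is $\theta\in B$ such that $\theta^*$ has an eigenvalue $\mu$ on $U$ with
$|\mu|>1$. Then $U'$ is a composition factor of the generalised $\mu$-eigenspace
of $\theta^*$ in $V$. It is therefore a composition factor of
$\ker(\theta^*-\mu)$, since each quotient
$\ker(\theta^*-\mu)^{j+1}/\ker(\theta^*-\mu)^j$ embeds in this $B'$-module.

Let $B_0\leqslant B'$ be the finite index subgroup fixing every member of
$\Lam(\theta)$. Lemma~\ref{eigenvalue}, applied to $U'$, gives $\psi\in[B_0,B_0]$
such that $\psi^*$ has an eigenvector in $\ker(\theta^*-\mu)$ with eigenvalue of
modulus greater than one. By Lemma~\ref{shared} there is
$\Lambda\in\Lam(\theta)\cap\Lam(\psi)$. But $\psi$ lies in the commutator subgroup
of the stabiliser of $\Lambda$, which contradicts (L4).

Finally, $(1-g)(1-g')$ vanishes on every composition factor, so it is nilpotent.
It is also diagonalisable, and hence zero.
\end{proof}

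\subsection{Finite groups acting on graphs}

Let $X$ be a finite connected graph without separating edges. An oriented edge
$e$ defines a non-zero class $[e]\in H^1(X;\Z)$, which counts the signed crossings
of $e$. These \emph{edge classes} generate $H^1(X;\Z)$. If we keep some of the
edges and collapse each component of the rest of $X$ to a point, then the
cohomology of the quotient graph is the span of the classes of the edges we kept.

\begin{lem}\label{count}
Let $O$ be a set of edge classes whose span has dimension $d\geqslant 2$, and let
$q$ be the number of its elements counted up to sign. Then $q\leqslant 3(d-1)$. If
there is no relation $\pm v\pm v'\pm v''=0$ between elements of $O$, then
$q\leqslant 2(d-1)$.
\end{lem}
\begin{proof}
Keep one edge for each of the $q$ classes and collapse the rest. The quotient has
rank $d$, and its edge classes are non-zero and distinct up to sign. So every
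vertex has valence at least three. A vertex of valence three gives a relation as
in the statement. Both bounds now follow by computing the Euler characteristic.
\end{proof}

We write $A=\Alt_{n+1}$, we let $A_{(i)}$ be the stabiliser of the point $i$, and
we let $\Std$ be the standard $n$-dimensional representation of $\Sym_{n+1}$.

\begin{lem}\label{edges}
Suppose that $A$ acts on $X$, with $H^1(X;\R)\cong\Std^{\oplus k}\oplus\R^c$ and
trivial action on $\R^c$. Assume that $n\geqslant 5$, or that $n=4$ and $k=1$. Then
every oriented edge of $X$ is fixed by some $A_{(i)}$.
\end{lem}
\begin{proof}
Let $e$ be an oriented edge, and write
\[
v=[e]=(v_1,\dots,v_{n+1};v_0),
\]
where $v_0\in\R^c$, the vectors $v_1,\dots,v_{n+1}\in\R^k$ sum to zero, and $A$
permutes the indices $1,\dots,n+1$. Let $O$ be the orbit of $v$, and let $q$ be its
size up to sign. Suppose that $v_1,\dots,v_{n+1}$ take $t$ distinct values and span
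a space of dimension $s$.

We claim that either $t=1$, or $t=2$ and one value is taken only once. Assume that
$t\geqslant 2$. If $v_0=0$, then the span of $O$ has dimension at most $sn$. If
$v_0\neq0$, then it has dimension at most $sn+1$, there are no three-term
relations, and $-v\notin O$; thus $|O|=q\leqslant 2sn$ by Lemma~\ref{count}. In
both cases
\begin{equation}\label{q}
q\leqslant 3sn-3 .
\end{equation}
If $-v\notin O$, then $|O|=q$ and $s\leqslant t-1$. If $-v\in O$, then $|O|=2q$, and
$s\leqslant t/2$ because the set of values is symmetric. So $|O|<3tn$. On the other
hand, $|O|$ is the multinomial coefficient given by the multiplicities of the
values, halved when $t=n+1$.

If $t\geqslant 4$, then $|O|\geqslant(n+1)n(n-1)\geqslant 3tn$, a contradiction.

If $t=3$, then $|O|\geqslant n(n+1)$. For $s=1$ we get
$q\geqslant\binom{n+1}2>3n-3$. For $s=2$ we have $n\geqslant 5$ and $-v\notin O$, so
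$q\geqslant 6n$. Both contradict~\eqref{q}.

Let $t=2$, so that $s=1$, and let $j$ be the smaller multiplicity. If
$2\leqslant j<\frac{n+1}2$, then $-v\notin O$ and again $q\geqslant\binom{n+1}2$,
contradicting~\eqref{q}. If $j=\frac{n+1}2$, then $n\geqslant 5$ and the two values
are opposite, so there are no three-term relations. Lemma~\ref{count} gives
\[
|O|\leqslant\max\{2n,\,4(n-1)\}<\tbinom{n+1}3\leqslant|O|,
\]
which is absurd. This proves the claim.

\smallskip
So the stabiliser $A_v$ of $v$ is $A$ or some $A_{(i)}$. In the latter case $O$
consists of $n+1$ classes, distinct up to sign and permuted in the natural way. It
remains to show that $A_v$ fixes $e$.

Let $\mathcal C$ be the set of edges with class $\pm v$. It consists of $e$ and the
separating edges of $X\smallsetminus e$. Hence the components of
$X\smallsetminus\mathcal C$ have no separating edges, and collapsing them yields a
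circle with edge set $\mathcal C$. The group $A_v$ acts on this circle by
rotations. If $A_v=A$, then this action is trivial, as $A$ is perfect.

Otherwise $A_v$ is generated by $3$-cycles. Such a $3$-cycle $g$ fixes a second
class $[e']\in O$, since $n+1\geqslant 5$. The edge $e'$ lies on an embedded circuit
in a component of $X\smallsetminus\mathcal C$. As $[ge']=[e']$, the edge $ge'$ lies
on the same circuit. So $g$ preserves this component, and the rotation is trivial.
\end{proof}

\begin{dfn}[The cage group]
The \emph{$(n+1)$-cage} has two vertices joined by edges $e_1,\dots,e_{n+1}$. We mark
it by $a_i=e_i\overline e_{n+1}$. Its automorphism group $\Sym_{n+1}\times\Z/2\Z$
then embeds in $\Out(F_n)$, and we let $K$ be its intersection with $\SOut(F_n)$.
Let $\chi\colon K\to\{\pm1\}$ record whether the two vertices are swapped. This
character is non-trivial, and its kernel is $A$. We write $H=H^1(F_n;\C)$. As a
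$K$-module, $H\cong\Std\otimes\chi$, where $K$ acts on $\Std$ by permuting the edges.
\end{dfn}

\begin{prop}\label{cage}
Let $n\geqslant 4$. Suppose that $K$ acts on $X$, with
$H^1(X;\C)\cong H^{\oplus k}\oplus\C^c$ and trivial action on $\C^c$. Assume that
$k\geqslant 1$, and that $k=1$ if $n=4$. Then $X$ has rank $n$.
\end{prop}
\begin{proof}
Subdivide so that no edge is inverted. Let $Z$ be the fixed subgraph of $A$, which
we also view as a subgraph of $Y=X/A$. The subgroups $A_{(i)}$ are maximal in $A$.
So by Lemma~\ref{edges} the preimage of a cell of $Y$ outside $Z$ consists of $n+1$
cells, with stabilisers $A_{(1)},\dots,A_{(n+1)}$. In particular $Z\neq\emptyset$,
since otherwise $X$ would be the disjoint union of the fixed subgraphs of the
$A_{(i)}$.

With complex coefficients, the cellular chain complex of $X$ splits
$K$-equivariantly as $C_*(Y)\oplus(\Std\otimes C_*(Y,Z))$. Thus
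\[
H_1(X)\cong H_1(Y)\oplus\big(\Std\otimes H_1(Y,Z)\big).
\]
The $K$-modules $H_1(X)$ and $H^1(X)$ are isomorphic. Hence the generator $\xi$ of
$K/A$ acts as $1$ on $H_1(Y)\cong\C^c$ and as $-1$ on $H_1(Y,Z)\cong\C^k$. So the
middle map of the exact sequence
\[
0\to H_1(Z)\to H_1(Y)\to H_1(Y,Z)\to\widetilde H_0(Z)\to0
\]
vanishes. Therefore $Z$ has $k+1$ components, and $\xi$ acts as $-1$ on
$\widetilde H_0(Z)$. This forces the involution $\xi$ to be transitive on the
components, so $k=1$ and the two components are swapped. But $\xi$ acts trivially
on $H_1(Z)\cong H_1(Y)$. This space must then be zero, that is, $c=0$.
\end{proof}

\subsection{Homomorphisms to \texorpdfstring{$\Out(F_m)$}{Out(Fm)}}

In this subsection $n<m<b(n)$, and $\phi\colon\SOut(F_n)\to\Out(F_m)$ is a
homomorphism. We put $V=H^1(F_m;\C)$. By Theorem~\ref{unipotent}, the transvections
and the groups $P$ and $I$ act unipotently on $V$.

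As in~\cite{K13,K15}, we decompose $V$ under $E$. A character of $E$ is given by a
subset $J\subseteq\{1,\dots,n\}$, defined up to complement: it sends
$\epsilon_i\epsilon_j$ to $-1$ when exactly one of $i,j$ lies in $J$. Let $V_0$ be
the fixed space of $E$, and let $V_i$ be the eigenspace corresponding to $J=\{i\}$.

\begin{lem}\label{rose}
If $n\geqslant 4$, then $V\cong H^{\oplus k}\oplus\C^c$ as a $W$-module, for some
$k$ and $c$.
\end{lem}
\begin{proof}
For distinct $i,j,p,q$, the groups $B_{ij}$ and $B_{pq}$ commute. By
Proposition~\ref{disjoint},
\begin{equation}\label{products}
(1-\epsilon_i\epsilon_j)(1-\epsilon_p\epsilon_q)=0
\quad\text{and}\quad
(1-\omega_{ij})(1-\epsilon_p\epsilon_q)=0
\end{equation}
on $V$. The first equation excludes the characters with
$2\leqslant|J|\leqslant n-2$, so
\[
V=V_0\oplus V_1\oplus\dots\oplus V_n .
\]
The second shows that $\omega_{ij}$ is trivial on $V_p$ for $p\notin\{0,i,j\}$. The
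group $W$ permutes $V_1,\dots,V_n$ transitively, and the stabiliser of $V_n$ is
generated by $E$ and the $\omega_{ij}$ with $i,j<n$. This stabiliser acts on $V_n$
by the same scalars as on the $n$th coordinate line of $H$. Inducing, we get
$V_1\oplus\dots\oplus V_n\cong H^{\oplus k}$.

It remains to show that $\omega_{12}$ is trivial on $V_0$. The group
$B=\langle B_{12},\epsilon_2\epsilon_3\rangle$ preserves
$V'=V_0\oplus V_1\oplus V_2$, as this is the common fixed space of the
$\epsilon_p\epsilon_q$ with $p,q\geqslant 3$. Let $U$ be a composition factor of the
$B$-module $V'$. The normal subgroup $I$ is trivial on $U$, and
$\omega_{12}^2=\epsilon_1\epsilon_2$ is central in $B/I$. So $\omega_{12}^2$ acts on
$U$ as $\pm1$.

Suppose that the sign is positive. The fixed space of $\epsilon_1\epsilon_2$ in $V'$
is $V_0$, so $\epsilon_2\epsilon_3$ and $\epsilon_1\epsilon_3$ are also trivial on
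$U$. By (R3), each of the four transvections generating $B_{12}$ then agrees with
its inverse on $U$. Being unipotent, they are trivial on $U$, and so is
$\omega_{12}$.

Whichever the sign, $-1$ is not an eigenvalue of $\omega_{12}$ on $U$. Hence it is
not an eigenvalue on $V_0$. Since $\omega_{12}^2$ is trivial on $V_0$, so is
$\omega_{12}$.
\end{proof}

\begin{lem}\label{Kmodule}
If $n\geqslant 4$, then $V\cong H^{\oplus k}\oplus\C^c$ as a $K$-module as well.
\end{lem}
\begin{proof}
Let $K_0\leqslant K$ be the stabiliser of the unoriented edge $e_{n+1}$. Collapsing
this edge shows that $K_0\leqslant W$, and $K_0\cap A=\Alt_n$ has index two in
$K_0$. By Lemma~\ref{rose}, $V$ is a sum of trivial and standard $\Alt_n$-modules.

We claim that $V$ is a sum of trivial and standard $A$-modules. Let $n\geqslant 5$.
A partition of $n+1$ other than $(n+1)$, $(n,1)$ and their transposes contains
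$(2,2)$ or $(3,1,1)$, and one can remove a box so that it still does. By the
branching rule, such a partition cannot occur in the $\Sym_{n+1}$-module induced
from $V|_A$, and the claim follows. If $n=4$ then $k\leqslant 1$, so $V|_A$ has at
most one non-trivial irreducible summand. It is not three-dimensional, as its
character is rational. It is not five-dimensional, as that module contains
non-trivial linear characters of $\Alt_4$. This proves the claim.

Thus $V|_K$ is a sum of copies of $1$, $\chi$, $H$ and $H\otimes\chi$. These restrict
to $K_0$ as
\[
1,\qquad\chi,\qquad\chi\oplus H',\qquad 1\oplus(H'\otimes\chi),
\]
where $H'$ has dimension $n-1$. As $H'$ is irreducible over $\Alt_n$, it is not
isomorphic to $H'\otimes\chi$. So the four restrictions have linearly independent
characters, and the multiplicities are those given by Lemma~\ref{rose}.
\end{proof}

When $n=3$ there are no commuting pairs $B_{ij}$, $B_{pq}$, and we use the small
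dimension instead. The next lemma should be compared with the results
of~\cite{K15} for $\Out(F_3)$.

\begin{lem}\label{three}
If $n=3$ and $V$ is non-trivial, then $H^1(F_m;\Q)=U\oplus\Q^{m-3}$ as an
$\SOut(F_3)$-module, where $U$ is $H_1(F_3;\Q)$ or $H^1(F_3;\Q)$ and the second
summand is trivial.
\end{lem}
\begin{proof}
The group $E$ acts non-trivially, since otherwise (R3) would make the unipotent
transvections trivial. As $m\leqslant 5$, we have
$V=V_0\oplus V_1\oplus V_2\oplus V_3$, where $V_1,V_2,V_3$ are lines.

We claim that $-1$ is not an eigenvalue of $\omega=\omega_{12}$. The groups $P$ and
$I$ are trivial on the composition factors of the $PB_{12}$-module $V$. So these
are irreducible modules over $\SL_2(\Z)$, which is generated by the unipotents
$\rho_{12}$ and $\rho_{21}$. One-dimensional factors are therefore trivial. The
central element $\omega^2$ acts as $-1$ on exactly one factor, which has dimension
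two. So a factor $U'$ on which $\omega$ has the eigenvalue $-1$ has dimension two or
three.

If $\dim U'=2$, then $\det\omega=1$ makes $\omega$ scalar on $U'$. As $\omega$
conjugates $\rho_{12}$ to $\rho_{21}^{-1}$, the action on $U'$ has cyclic image,
contradicting irreducibility. If $\dim U'=3$, then there are only two factors, and
so $\rho_{31}\in P$ satisfies $(\rho_{31}-1)^2=0$ on $V$. The same holds for all
transvections. Thus $\rho_{12}-1$ and $\rho_{21}-1$ have rank at most one on $U'$,
and so $U'$ has a non-zero fixed vector, again a contradiction. This proves the
claim, and shows that $\omega$ is trivial on $V_0\oplus V_3$.

Let $N$ be the nilpotent logarithm of $\gamma_{13}$ on $V$. In $\Out(F_3)$ we have
$\omega\gamma_{13}\omega^{-1}=\gamma_{23}=\gamma_{13}^{-1}$, so $N$ anticommutes with
$\omega$. By (R3) it also anticommutes with $\epsilon_1\epsilon_3$. Hence $N$
preserves the eigenspaces $V_0\oplus V_3$ and $V_1\oplus V_2$ of $\omega^2$, and
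vanishes on the first. Its kernel in the second is non-zero and invariant under
$\langle\omega,\epsilon_1\epsilon_3\rangle$, which acts irreducibly there. So $N=0$.

By Magnus~\cite{Magnus}, the kernel of $\Aut(F_3)\to\GL_3(\Z)$ is the normal closure
of $\gamma_{13}$. This is also its normal closure in $\SAut(F_3)$, since
$\epsilon_1$ centralises $\gamma_{13}$. Thus our representation factors through
$\SL_3(\Z)$. By~\cite[Section 16]{BMS}, it agrees on a finite index subgroup with an
algebraic representation of $\SL_3$ over $\Q$. Both send elementary matrices to
unipotents, which have unique unipotent roots, and so they agree everywhere. The
only non-trivial irreducible algebraic representations of dimension at most five
are the standard one and its dual.
\end{proof}

\begin{thm}\label{free}
Let $n\geqslant 3$, $m<b(n)$ and $m\neq n$. Then every homomorphism
$\phi\colon\SOut(F_n)\to\Out(F_m)$ is trivial.
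\end{thm}
\begin{proof}
For $m<n$ this follows from Theorem~\ref{small} and Corollary~\ref{homology}. Let
$m>n$, and suppose that $\phi$ is non-trivial. The proof of
Corollary~\ref{homology} shows that $W$ acts non-trivially on $V$.

\medskip\noindent\textbf{Case 1:} $n\geqslant 4$.

In Lemma~\ref{Kmodule} we have $k\geqslant 1$, and $k=1$ if $n=4$, since then
$m\leqslant 6$. Realise $\phi|_K$ on a graph using Theorem~\ref{realise}.
Proposition~\ref{cage} gives $m=n$, a contradiction.

\medskip\noindent\textbf{Case 2:} $n=3$.

Let $U$ be as in Lemma~\ref{three}, and let $M$ be the projection of $H^1(F_m;\Z)$
to $U$. It is an $\SL_3(\Z)$-invariant lattice, and hence is isomorphic to
$H_1(F_3;\Z)$ or to $H^1(F_3;\Z)$. In the first case let $T=K$. In the second let
$T\cong\Sym_4$ be the automorphism group of a marked tetrahedral graph.

Both the homology of the $4$-cage and the cohomology of the tetrahedral graph are
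lattices of integer vectors with four coordinates summing to zero. The coordinates
are indexed by the edges of the cage, and by the faces of the tetrahedron,
respectively. In both cases $T$ acts by $\Std\otimes\operatorname{sgn}$, and so lies
in $\SOut(F_3)$. We may thus identify $M$ with
\[
\{x\in\Z^3\mid x_1+x_2+x_3\text{ is even}\},
\]
with $T$ acting as the rotation group of the cube. A vector of $M$ whose orbit has
fewer than $12$ elements lies on a coordinate axis or on a main diagonal, and so
belongs to the proper subgroup $2\Z^3$.

Realise $\phi|_T$ on a graph $X$. Edge classes generate $H^1(X;\Z)$, so there is an
edge $e$ such that the orbit $O$ of $[e]$ has at least $12$ elements. If $[e]$ had a
non-zero component in $\Q^{m-3}$, then $O$ would contain no opposite pairs and
satisfy no three-term relations, and Lemma~\ref{count} would give
$|O|\leqslant 2(4-1)$. So $O$ spans $U$.

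Keep the orbit of $e$ and collapse the rest of $X$. The quotient $X'$ has rank
three, no separating edges, and at least six edge classes up to sign. After
erasing vertices of valence two it is therefore trivalent, with six edges whose
classes are distinct up to sign. It has no loops or multiple edges, so it is the
tetrahedral graph. The group $T$ acts faithfully on it, and thus fixes no point.

However, the kernel of $H_1(X;\Q)\to H_1(X';\Q)$ is a trivial $T$-module of dimension
$m-3>0$. It is the direct sum of the first homology groups of the collapsed
components. So one of these components is $T$-invariant, and its image in $X'$ is a
fixed point. This is a contradiction.
\end{proof}

\subsection{Automorphisms of RAAGs}

For a vertex $v$ of $\Gamma$, let $\lk(v)$ be the set of its neighbours, and let
$\st(v)=\lk(v)\cup\{v\}$. Write $v\leqslant w$ if $\lk(v)\subseteq\st(w)$. This is a
preorder. Each of its equivalence classes is either a clique of vertices with equal
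stars, or a discrete set of vertices with equal links \cite[Section 2]{CV}.

By Laurence~\cite{Laurence}, $\Aut(A_\Gamma)$ is generated by inversions of vertices,
partial conjugations (which send each vertex to a conjugate), transvections
$v\mapsto vw$ with $v\leqslant w$ and $v\neq w$, and symmetries of $\Gamma$. The first
three types generate a normal subgroup, whose image in $\Out(A_\Gamma)$ is denoted by
$\Out^0(A_\Gamma)$.

Let $M_{\geqslant v}$ be the subspace of $H_1(A_\Gamma;\R)$ spanned by the vertices
$w\geqslant v$. Let $M_{>v}$ be spanned by those among them which are not equivalent
to $v$. Both subspaces are $\Out^0(A_\Gamma)$-invariant. For the class $\Delta$ of $v$
we put $M_\Delta=M_{\geqslant v}/M_{>v}$, a module of dimension $|\Delta|$. As
in~\cite{Wade}, the action of $\Out^0(A_\Gamma)$ on $H_1(A_\Gamma;\R)$ is block
triangular, with diagonal blocks $M_\Delta$.

\begin{lem}\label{pure}
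If $\Gamma$ has at most $b(n)$ vertices, then every homomorphism
$\SOut(F_n)\to\Out(A_\Gamma)$ has image in $\Out^0(A_\Gamma)$.
\end{lem}
\begin{proof}
The group $\Out(A_\Gamma)$ permutes the subspaces $M_{\geqslant v}$, and by
Corollary~\ref{sets} the image of $\SOut(F_n)$ preserves each of them. An element of
the image is thus the product of an element of $\Out^0(A_\Gamma)$ and a symmetry
preserving every equivalence class. Such a symmetry is a product of transpositions
of equivalent vertices, and these are products of transvections and inversions.
\end{proof}

\section{The main result}

\begin{thm}\label{main}
Let $n\geqslant 3$, and let $\Gamma$ have fewer than $b(n)$ vertices. There is a
non-trivial homomorphism $\SOut(F_n)\to\Out(A_\Gamma)$ if and only if $\Gamma$
satisfies \textup{(S)} or \textup{(J)}. This equivalence fails for the discrete graph
with $b(n)$ vertices.
\end{thm}
\begin{proof}
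Put $G=\SOut(F_n)$. We saw in the introduction that each of (S) and (J) is
sufficient. Suppose that $\phi\colon G\to\Out(A_\Gamma)$ is non-trivial and that (S)
fails. We will prove (J).

By Lemma~\ref{pure}, $\phi(G)\leqslant\Out^0(A_\Gamma)$. If every $M_\Delta$ were a
trivial $G$-module, then the finite group $W$ would act unipotently, and hence
trivially, on $H_1(A_\Gamma)$. As in Corollary~\ref{homology}, $\phi$ would then be
trivial. So some $M_\Delta$ is non-trivial, and $|\Delta|\geqslant n$ by
Theorem~\ref{small}. Since (S) fails, $\Delta$ is discrete, and its vertices have a
common link $\Sigma$.

Let $v\in\Sigma$ and $v\leqslant w$. Then $\Delta\subseteq\lk(v)\subseteq\st(w)$. As
$\Delta$ is discrete and has more than one vertex, $w\notin\Delta$, and so
$w\in\Sigma$. Hence the generators of $\Out^0(A_\Gamma)$ preserve the normal closure
of $\Sigma$, and we get an outer action of $G$ on the quotient
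\[
A_{\Gamma\smallsetminus\Sigma}=A_\Theta*A_{\Gamma_1}*\dots*A_{\Gamma_s}.
\]
Here $\Theta\supseteq\Delta$ is the set of isolated vertices of
$\Gamma\smallsetminus\Sigma$, and the $\Gamma_i$ are its other components. The groups
$A_{\Gamma_i}$ are freely indecomposable and not cyclic, so $G$ permutes their
conjugacy classes, by Kurosh's theorem. By Corollary~\ref{sets} it preserves each
class. Killing these factors, we obtain an outer action
\[
\psi\colon G\to\Out(A_\Theta)
\]
on a free group. It is non-trivial, as $M_\Delta$ is a subquotient of
$H_1(A_\Theta;\R)$. Theorem~\ref{free} gives $|\Theta|=n$, and therefore
$\Theta=\Delta$.

Suppose that $s\geqslant 1$. Each $g\in G$ is represented by an automorphism of
$A_{\Gamma\smallsetminus\Sigma}$ which preserves $A_{\Gamma_1}$. A non-trivial free
factor is its own normaliser, so this representative is unique up to conjugations by
elements of $A_{\Gamma_1}$. The automorphism it induces on the quotient $A_\Theta$
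thus depends only on $g$, and $\psi$ lifts to a homomorphism $G\to\Aut(F_n)$. But
$\Aut(F_n)$ embeds in $\Out(F_{n+1})$, and $n+1<b(n)$. This contradicts
Theorem~\ref{free}.

So $s=0$, and $\Gamma$ is the join of $\Delta$ and $\Sigma$. This is condition (J).

\smallskip
Finally, by Corollary~\ref{sets} the group $G$ acts non-trivially on a set of
$b(n)+1$ elements. Let it permute the edges of the $(b(n)+1)$-cage accordingly. The
action on the homology of the cage is non-trivial, so we get a non-trivial
homomorphism $G\to\Out(F_{b(n)})$. The discrete graph with $b(n)$ vertices has no two
vertices with equal stars, and does not satisfy (J), since $b(n)\neq n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} N.~Avni and T.~Gelander, \emph{Cosets with constant characteristic
polynomial}, arXiv:2609.27204.

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence
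subgroup problem for $\SL_n$ $(n\geqslant3)$ and $\mathrm{Sp}_{2n}$
$(n\geqslant2)$}, Publ. Math. IH\'ES \textbf{33} (1967).

\bibitem{BKP} B.~Baumeister, D.~Kielak and E.~Pierro, \emph{On the smallest
non-abelian quotient of $\Aut(F_n)$}, Proc. London Math. Soc. \textbf{118} (2019);
arXiv:1705.02885.

\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for
$\Out(F_n)$ I: Dynamics of exponentially-growing automorphisms}, Ann. of Math.
\textbf{151} (2000).

\bibitem{BP} O.~Bogopolski and D.~Puga, \emph{On the embedding of the outer
automorphism group $\Out(F_n)$ of a free group of rank $n$ into the group
$\Out(F_m)$ for $m>n$}, Algebra and Logic \textbf{41} (2002).

\bibitem{BV03} M.~R.~Bridson and K.~Vogtmann, \emph{Homomorphisms from automorphism
groups of free groups}, Bull. London Math. Soc. \textbf{35} (2003).

\bibitem{BV11} M.~R.~Bridson and K.~Vogtmann, \emph{Actions of automorphism groups of
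free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv.
\textbf{86} (2011).

\bibitem{BV12} M.~R.~Bridson and K.~Vogtmann, \emph{Abelian covers of graphs and maps
between outer automorphism groups of free groups}, Math. Ann. \textbf{353} (2012).

\bibitem{CV} R.~Charney and K.~Vogtmann, \emph{Finiteness properties of automorphism
groups of right-angled Artin groups}, Bull. London Math. Soc. \textbf{41} (2009).

\bibitem{Culler} M.~Culler, \emph{Finite groups of outer automorphisms of a free
group}, Contemp. Math. \textbf{33} (1984).

\bibitem{FP} E.~Formanek and C.~Procesi, \emph{The automorphism group of a free group
is not linear}, J. Algebra \textbf{149} (1992).

\bibitem{Gersten} S.~M.~Gersten, \emph{A presentation for the special automorphism
group of a free group}, J. Pure Appl. Algebra \textbf{33} (1984).

\bibitem{Kh} D.~G.~Khramtsov, \emph{Finite groups of automorphisms of free groups},
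Mat. Zametki \textbf{38} (1985).

\bibitem{K13} D.~Kielak, \emph{Outer automorphism groups of free groups: linear and
free representations}, J. London Math. Soc. \textbf{87} (2013).

\bibitem{K15} D.~Kielak, \emph{Low-dimensional free and linear representations of
$\Out(F_3)$}, J. Group Theory \textbf{18} (2015).

\bibitem{K16} D.~Kielak, \emph{Outer actions of $\Out(F_n)$ on small right-angled
Artin groups}, arXiv:1607.07031.

\bibitem{Laurence} M.~R.~Laurence, \emph{A generating set for the automorphism group
of a graph group}, J. London Math. Soc. \textbf{52} (1995).

\bibitem{Magnus} W.~Magnus, \emph{\"Uber $n$-dimensionale Gittertransformationen},
Acta Math. \textbf{64} (1935).

\bibitem{Steinberg} R.~Steinberg, \emph{Lectures on Chevalley groups}, Yale
University, 1968.

\bibitem{TZ} P.~H.~Tiep and A.~E.~Zalesskii, \emph{Minimal characters of the finite
classical groups}, Comm. Algebra \textbf{24} (1996).

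\bibitem{Toinet} E.~Toinet, \emph{Conjugacy $p$-separability of right-angled Artin
groups and applications}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem{Wade} R.~D.~Wade, \emph{Johnson homomorphisms and actions of higher-rank
lattices on right-angled Artin groups}, J. London Math. Soc. \textbf{88} (2013).

\bibitem{Zi} B.~Zimmermann, \emph{\"Uber Hom\"oomorphismen $n$-dimensionaler
Henkelk\"orper und endliche Erweiterungen von Schottky-Gruppen}, Comment. Math.
Helv. \textbf{56} (1981).

\end{thebibliography}

\end{document}
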